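\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{openproblem}[thm]{Open problem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\NP}{\mathcal{NP}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\off}{off}

\newcommand{\problem}[4]{\par\medskip\noindent{\bf Problem} \textsc{#1}:\par\smallskip
\noindent\begin{tabular}{@{}lp{10.3cm}}
{\bf Instance:} & #2 \\
{\bf #3:} & #4
\end{tabular}\par\medskip}

\title[A cube-root exponent for polytope verification]{A cube-root exponent for polytope
verification and vertex enumeration}
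\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the problem of deciding, in variable dimension, whether a system
of $m$ linear inequalities describes the convex hull of $n$ given points. We give
a deterministic algorithm which needs polynomial space and, up to a
polynomial factor, time $2^{O(\min\{m,n\}^{1/3}\log^5(m+n))}$. Nothing is assumed
about degeneracy or about the number of vertices or facets missing
from the input. As consequences we obtain algorithms of the same complexity for
recognizing slack matrices and for enumerating the vertices or facets of a
polytope. The enumeration algorithms detect by themselves when their list is
complete.
\end{abstract}

\maketitle

\section{Introduction}

Converting the inequality description of a polytope into its vertex
description, and back, is a basic task of polyhedral computation (see the survey
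\cite{kp}), with applications ranging from combinatorial optimization to
program verification \cite{ais}. The classical approaches are the double
description method \cite{mrtt} and pivoting \cite{af}. Since the output may be
exponentially larger than the input, running times are measured in terms of both.
In this sense the conversion is polynomially equivalent to a decision problem,
\textsc{Polytope Verification}, which asks whether $m$ given inequalities and $n$ given
points describe the same polytope \cite{abs,kp}. The latter problem is also equivalent to
the recognition of slack matrices \cite{ggk}.

Polynomial algorithms exist in fixed dimension \cite{chazelle}, for simple and
for simplicial polytopes \cite{af,bfm}, for the vertices of 0/1-polytopes
\cite{bl}, and for bounded branch-width \cite{rs}. On degenerate polytopes,
however, the standard methods can take superpolynomial time \cite{abs,bremner}.
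The work closest to ours is that of Joswig and Ziegler \cite{jz}, who express the
completeness of a description by a homology group, and that of Allamigeon, Id-Sahra and Strub
\cite{ais}, who certify it by a covering of the normal fan. Both criteria
involve simplicial complexes which can have exponential size. The complexity of
the general problem is a long-standing open question \cite{kp,ggk,ais}. With $N=m+n$,
exhaustive search takes $2^{O(N)}$ steps, and we know of no published bound of the
form $2^{o(N)}$.

Here we show that \textsc{Polytope Verification} can be solved in subexponential
time, with the exponent $N^{1/3+o(1)}$. Our algorithm branches on
facets and vertex figures, and it remembers those which it has already found to be
described completely. Its main ingredient is a stopping rule. Roughly speaking, suppose
that about $n^{1/3}$ facets and equally many vertex figures are described completely, that
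each given point lies on almost all of these facets, and that each given
inequality is tight at almost all of these vertices. Then no vertex is missing.
The rule has to hold even when exponentially many vertices and facets
might be missing. We prove it by counting sign patterns in the tangent cone at
a single missing vertex. The exact bounds are given in
Theorems~\ref{th:verification}--\ref{th:slack}. They do not decide
whether the problem can be solved in polynomial time.

Several ideas come from elsewhere. Unbalanced branching on a frequent element is
the basis of the algorithm of Fredman and Khachiyan for monotone duality \cite{fk}, and
doubling weights on a set of small weight is familiar from Clarkson's algorithm for
linear programming \cite{clarkson}. Playing a small number of facets against a small
number of vertices by means of a random point goes back to Figiel, Lindenstrauss and Milman
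\cite{flm}; their argument is metric, whereas ours uses only signs.

Section~\ref{se:prelim} fixes the language of double descriptions, and
Section~\ref{se:results} lists the problems and the theorems. The stopping rule and the
algorithm are developed in Section~\ref{se:proofs}. The last section comments on
unbounded polyhedra.

\section{Preliminaries}\label{se:prelim}

\subsection{Double descriptions}

We work with cones, for which duality is most transparent; see \cite{schrijver} for
the standard facts used below. Throughout, $\log$ is the binary logarithm and
$[r]=\{1,\dots,r\}$.

Let $E$ be a finite-dimensional real vector space. A \emph{pair} $\I=(V,A)$ on $E$
consists of a finite family $V$ in $E$ and a finite family $A$ in $E^*$ such that
$a(v)\ge 0$ for all $a\in A$ and $v\in V$. The members of $V$ and of $A$ are called the
\emph{vectors} and the \emph{functionals} of $\I$, and together they are its \emph{elements}.
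The pair defines two cones
\[
 Q=Q(\I)=\cone V \quad\subseteq\quad
 P=P(\I)=\{z\in E : a(z)\ge 0 \text{ for all } a\in A\},
\]
and it is \emph{complete} if $P=Q$. The \emph{dual pair} $(A,V)$ on $E^*$ has the
cones $P^*\subseteq Q^*$. By the Farkas lemma, it is complete if and only if $\I$ is.

A functional $a$ and a vector $v$ are \emph{incident} if $a(v)=0$. For an element $x$,
let $\off(x)$ be the set of elements of the other kind which are not incident with $x$.
A list of elements of one kind is \emph{$s$-spread} if every element of the other
kind is incident with all but at most $s$ members of the list.

\subsection{Minors and reductions}\label{se:minors}

Each element $x$ defines a \emph{minor} $\I_x$. For a functional $a$, the minor $\I_a$
is the pair on $\ker a$ formed by the vectors incident with $a$ and the restrictions
of all functionals. Its cones are $Q\cap\ker a$ and $P\cap\ker a$. Dually, for a vector
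$v$, the minor $\I_v$ is the pair on $E/\R v$ formed by the images of all vectors and the functionals
incident with $v$. Its cones are the images of $Q$ and $P$. Indeed, if $z$ satisfies
the inequalities which are tight at $v$, then $z+tv\in P$ for large $t$.
Geometrically, the two operations pass to a face and to a face figure.
In both cases exactly the elements of $\off(x)$ are deleted, and $x$ becomes zero.

We call $x$ \emph{settled} if $\I_x$ is complete. Thus
\begin{equation}\label{eq:settled}
\begin{aligned}
 a \text{ is settled} \quad&\Longleftrightarrow\quad P\cap\ker a\subseteq Q, \\
 v \text{ is settled} \quad&\Longleftrightarrow\quad P\subseteq Q+\R v .
\end{aligned}
\end{equation}
In particular, all minors of a complete pair are complete.

Let $\lin$ denote the lineality space. A pair is \emph{balanced} if
$\spn P=\spn Q$ and $\lin P=\lin Q$. Complete pairs are balanced. The
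\emph{reduction} of a balanced pair is obtained by passing to the space
$\spn Q/\lin Q$ and deleting all elements which become zero. The result is
\emph{reduced}: its vectors span the space, its functionals span the dual space,
and none of its elements is zero. Its cones are $Q/\lin Q$ and $P/\lin Q$. Hence
reduction changes neither the completeness of the pair nor the settledness of a
remaining element.

Elements keep their names under minors and reductions. As long as $a$ and $v$ are both
present, the number $a(v)$ stays the same.

\subsection{Model of computation}\label{se:model}

All data are rational and encoded in binary, and we count the steps of a Turing
machine. The notation $O^*$ suppresses a factor which is polynomial in the length of the
input.

Linear programming finds the functionals which vanish on $P$ and the vectors
which lie in $\lin Q$ in polynomial time \cite{schrijver}. So we can test in polynomial
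time whether a pair is balanced, and compute its reduction. Any reduced pair obtained
from the input by minors and reductions lives on a space $E'/E''$, where $E'$ and
$E''$ are spanned by input vectors. We store it by the corresponding index sets, so that
encoding lengths do not grow along a sequence of such operations.

\section{Statement of problems and main results}\label{se:results}

In all of the following problems the dimension belongs to the input. The central one
compares two descriptions.

\problem{Polytope Verification}
{A system $Bx\le c$ of $m$ rational inequalities in $d$ variables, and points
$p_1,\dots,p_n\in\Q^d$, where $m,n\ge1$.}
{Question}{Is $\{x\in\R^d : Bx\le c\}=\conv\{p_1,\dots,p_n\}$?}

In the second problem, one description is to be computed from the other.

\problem{Vertex Enumeration}
{A system of $m$ rational inequalities defining a polytope.}
{Task}{List all vertices of the polytope, and halt.}

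The problem \textsc{Facet Enumeration} asks in the same way for the facets of the
convex hull of $m$ given points. Finally, a \emph{slack matrix} of a polytope or of a
polyhedral cone records the slacks of a generating set (the rows) in a defining system of
inequalities (the columns). The recognition of these matrices was studied in \cite{ggk,acf}.

\problem{Slack Matrix Recognition}
{A nonnegative matrix $M\in\Q^{n\times m}$.}
{Question}{Is $M$ a slack matrix of some polytope of positive dimension?}

Our results are the following three theorems.

\begin{thm}\label{th:verification}
The completeness of a pair with $n$ vectors and $m$ functionals can be decided
deterministically in polynomial space and in time
\begin{equation}\label{eq:time}
 O^*\Bigl(2^{\,O(\min\{m,n\}^{1/3}\,\log^5(m+n))}\Bigr).
\end{equation}
The same bounds hold for \textsc{Polytope Verification}.
\end{thm}

\begin{thm}\label{th:enumeration}
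\textsc{Vertex Enumeration} and \textsc{Facet Enumeration} can be solved
deterministically in total time \eqref{eq:time}, where $n$ is the number of vertices,
respectively facets, in the output. No bound on $n$ has to be supplied.

More precisely, given any $n$ vertices, respectively facets, one can in time
\eqref{eq:time} either find another one or decide that there is none.
\end{thm}

\begin{thm}\label{th:slack}
\textsc{Slack Matrix Recognition} can be solved deterministically in polynomial
space and in time \eqref{eq:time}. The same is true for slack matrices of
polyhedral cones.
\end{thm}

\begin{rem}
Theorem~\ref{th:verification} depends on the inclusion $Q\subseteq P$, which is
easy to check. Without this inclusion, deciding whether a polytope given by
inequalities is contained in the convex hull of given points is co-$\NP$-complete \cite{fo}.
\end{rem}

Our bound is still far from the one known for monotone duality \cite{fk}.

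\begin{openproblem}
Can \textsc{Polytope Verification} be solved in quasi-polynomial time?
\end{openproblem}

\section{Proofs of the results}\label{se:proofs}

\subsection{Settled elements}

We first record how settled elements behave.

\begin{lemma}\label{le:settled}
Let $\I$ be a pair.
\begin{enumerate}
\item[(a)] A settled element of $\I$ which is present in a minor $\I_y$ is settled
in $\I_y$.
\item[(b)] If $\I$ is balanced and incomplete, then its reduction deletes no
settled element.
\item[(c)] If $\I$ is reduced and incomplete, then it has an unsettled functional
and an unsettled vector.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By duality we may assume that the settled element is a functional $a$. If $y$ is a
functional, intersect the inclusion $P\cap\ker a\subseteq Q$ with $\ker y$. If $y$ is a
vector, then $a(y)=0$. So every point of $P(\I_y)\cap\ker a$ is the image of a point of
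$P\cap\ker a\subseteq Q$, and hence lies in $Q(\I_y)$.

(b) A deleted functional vanishes on $P$, and a deleted vector lies in $\lin Q$. If
such an element were settled, then \eqref{eq:settled} would give $P\subseteq Q$.

(c) The cone $P$ is pointed, so one of its extreme rays is spanned by a point
$u\notin Q$. Reduced pairs on spaces of dimension at most one are complete.
Hence $\dim E\ge2$, and some $a\in A$ vanishes at $u$. This functional is
unsettled. The second claim follows by duality.
\end{proof}

\subsection{A stopping rule}

The next lemma is the heart of the paper. It says that an incomplete pair cannot
have long spread lists of settled elements of both kinds.

\begin{lemma}\label{le:stop}
Let $\I$ be a reduced incomplete pair with at most $n$ vectors and at most $m$
functionals, and let $s\ge2$ be an integer. Let $v_1,\dots,v_L$ be an $s$-spread list of settled
vectors and let $a_1,\dots,a_K$ be an $s$-spread list of settled functionals, with
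$K\ge 1$ and $a_k(v_i)=0$ for all $k$ and $i$. Then for every integer $r$ with
$3\log(2m)\le r\le L$,
\begin{equation}\label{eq:stop}
 K\ \le\ s\Bigl(r+1+\frac{2ns^2r^2}{L^2}\Bigr)\ln(Kr+1).
\end{equation}
\end{lemma}

Let us first explain the idea. If $u$ spans a missing extreme ray, then $u+t v_i$
is a positive combination of given vectors for every $i$ and large $t$. We take $r$ of these
representations and discard a random part of each. As there are few inequalities,
a small multiple of $u$ can usually still be subtracted from the sum of the remaining parts.
Since $v_1$ is settled, this leads to a linear relation whose signs reveal much about the random
choice. On the other hand, the $r$ vectors can be chosen so that all these relations lie in a
space of dimension about $r+ns^2r^2/L^2$, and such a space has few sign patterns.

For the last step we use the following standard consequence of the Sauer--Shelah
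lemma.

\begin{prop}\label{pr:patterns}
Let $g_1,\dots,g_t$ be linear forms on a real vector space $Y$ of dimension at most $p$.
As $y$ ranges over $Y$, there are at most $(t+1)^p$ different sets
$\{i\in[t] : g_i(y)>0\}$.
\end{prop}

\begin{proof}
For each $T\subseteq[t]$ of size $p+1$ there is a relation $\sum_{i\in T}c_ig_i=0$
with some $c_i>0$. None of our sets meets $T$ exactly in $\{i\in T: c_i>0\}$, as this would give
$\sum_{i\in T}c_ig_i(y)>0$. So no set of size $p+1$ is shattered. By
\cite{sauer,shelah}, a family of subsets of $[t]$ with this property has at most
$\sum_{i\le p}\binom ti\le(t+1)^p$ members.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:stop}]
Let $u\notin Q$ span an extreme ray of the pointed cone $P$. Since the $a_k$ are settled,
\begin{equation}\label{eq:positive}
 a_k(u)>0\qquad\text{for all }k\in[K].
\end{equation}
Let $D=\dim E$, and note that $D\le n$ because the vectors span $E$. Choose linearly independent
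functionals $b_1,\dots,b_{D-1}\in A$ which vanish at $u$. For $z\in E$ put
\[
 \supp z=\{j\in[D-1] : b_j(z)\ne0\},
\]
and let $B_i=\supp v_i$. Each index $j$ lies in at most $s$ of the sets $B_i$. Since the
$b_j$ are nonnegative on $V$, the support of a positive combination of vectors of $\I$ is the
union of their supports.

\medskip\noindent
\emph{Step 1: Choosing $r$ of the vectors $v_i$.}
Let $S\subseteq[L]$ have size $r$. Call $w\in V$ \emph{crossing} if $\supp w$ is
contained in $\bigcup_{i\in S}B_i$, but in no single set $B_i$ with $i\in S$. Let $C$ be the
family of crossing vectors, let $c_j=|\{i\in S: j\in B_i\}|$, and put
\[
 q=|C|+\sum_{j=1}^{D-1}\binom{c_j}2 .
\]
Choose $S$ uniformly at random. It contains two given distinct indices with probability at most
$(r/L)^2$. Therefore each $\binom{c_j}2$ has expectation at most $s^2(r/L)^2$.

Now consider $w\in V$. If its support is empty, it is never crossing. Otherwise fix
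$j_0\in\supp w$, and for each $i\in[L]$ with $j_0\in B_i$ and $\supp w\not\subseteq B_i$ fix
$j_i\in\supp w\setminus B_i$. If $w$ is crossing, then $S$ contains one of these
at most $s$ indices $i$, together with one of the at most $s$ indices $i'\neq i$ for which
$j_i\in B_{i'}$. So $w$ is crossing with probability at most $s^2(r/L)^2$.

Hence we can fix a set $S$ with
\begin{equation}\label{eq:q}
 q\le 2ns^2r^2/L^2 .
\end{equation}
After renumbering, $S=[r]$.

\medskip\noindent
\emph{Step 2: A space with few sign patterns.}
Consider the vector space
\[
 Y=\Bigl\{(y_1,\dots,y_r)\in E^r :\ \supp y_i\subseteq B_i \text{ for all } i,\ \
 \sum_{i=1}^r y_i\in\R u+\spn C\Bigr\}.
\]
We claim that $\dim Y\le r+q$. The linear map which sends $y\in Y$ to the class of
$\sum_i y_i$ modulo $\R u$ has rank at most $|C|$. To bound its kernel, choose
$\tau\in E^*$ with $\tau(u)=1$, so that $\tau,b_1,\dots,b_{D-1}$ is a basis of $E^*$. A tuple in
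the kernel is determined by the $r$ numbers $\tau(y_i)$ and, for each $j$, by the $c_j$
numbers $b_j(y_i)$ with $j\in B_i$. These $c_j$ numbers add up to zero, which leaves
$\max\{c_j-1,0\}\le\binom{c_j}2$ degrees of freedom. This proves the claim.

The \emph{pattern} of $y\in Y$ is the set
\[
 \Pi(y)=\{(k,i)\in[K]\times[r] : a_k(y_i)>0\}.
\]
By Proposition~\ref{pr:patterns} there are at most $(Kr+1)^{r+q}$ patterns.

\medskip\noindent
\emph{Step 3: A random point of $Q$.}
Let $i\in[r]$. As $v_i$ is settled and belongs to $Q$, there is $t_i>0$ with $u+t_iv_i\in Q$.
Fix $V_i\subseteq V$ such that $u+t_iv_i$ is a combination of the vectors in $V_i$
with positive coefficients. Every $w\in V_i$ has $\supp w\subseteq B_i$.
For $\Omega\subseteq[K]\times[r]$, let $x_i$ be the sum of those $w\in V_i$ which satisfy
\[
 (k,i)\in\Omega\quad\text{ for all $k$ with } a_k(w)>0 .
\]
Then $x_i\in Q$, $\supp x_i\subseteq B_i$, and
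\begin{equation}\label{eq:zero}
 a_k(x_i)=0\qquad\text{whenever }(k,i)\notin\Omega .
\end{equation}
Put $x=x_1+\dots+x_r$. Call $\Omega$ \emph{good} if $a(x)>0$ for every $a\in A$ with
$a(u)>0$.

Let $\Omega$ contain each $(k,i)$ independently with probability $1-1/s$. The
list $a_1,\dots,a_K$ is $s$-spread, so a given $w\in V_i$ occurs in $x_i$ with probability
at least $(1-1/s)^s\ge1/4$. If $a\in A$ satisfies $a(u)>0$, then $a$ is positive on some $w\in V_i$, and
thus $a(x_i)>0$ with probability at least $1/4$. The points $x_1,\dots,x_r$ are stochastically independent.
Consequently, $\Omega$ fails to be good with probability at most
$m(3/4)^r\le m\,2^{-r/3}\le1/2$.

\medskip\noindent
\emph{Step 4: Every good set contains a pattern of size at least $K$.}
If $\Omega$ is good, then $x-\theta u\in P$ for some $\theta>0$. Since $v_1$ is settled,
$x-\theta u+tv_1\in Q$ for some $t\in\R$. The support of this point is contained in
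$B_1\cup\dots\cup B_r$. So if we write the point as a positive combination of vectors of
$\I$, each of these vectors either is crossing or has its support in some $B_i$ with $i\in[r]$.
Grouping the terms gives
\[
 x-\theta u+tv_1=z_1+\dots+z_r+z,
\]
where $z_i\in Q$, $\supp z_i\subseteq B_i$ and $z\in\cone C$. Define
\[
 y_1=x_1+tv_1-z_1,\qquad y_i=x_i-z_i\quad(2\le i\le r).
\]
Then $\supp y_i\subseteq B_i$ and $\sum_iy_i=\theta u+z$, so $y=(y_1,\dots,y_r)$ lies in $Y$.

Since $a_k(v_1)=0$ and $a_k(z_i)\ge0$, we have $a_k(y_i)\le a_k(x_i)$ for all $k$ and
$i$. By \eqref{eq:zero} this gives $\Pi(y)\subseteq\Omega$. Moreover, \eqref{eq:positive} shows that
\[
 \sum_{i=1}^r a_k(y_i)=\theta a_k(u)+a_k(z)>0\qquad\text{for all }k\in[K].
\]
Hence for every $k$ the pattern $\Pi(y)$ contains some $(k,i)$, and $|\Pi(y)|\ge K$.

\medskip\noindent
\emph{Step 5: Counting.}
The space $Y$ does not depend on $\Omega$. A fixed set of size at least $K$ is contained
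in $\Omega$ with probability at most $(1-1/s)^K\le e^{-K/s}$. Steps 2--4 therefore yield
\[
 \tfrac12\ \le\ (Kr+1)^{r+q}\,e^{-K/s}.
\]
Thus $K\le s(r+q+1)\ln(Kr+1)$, and \eqref{eq:stop} follows from \eqref{eq:q}.
\end{proof}

Note that the proof counts only the elements of $\I$. The number of extreme rays of $P$ and
the number of facets of $Q$ do not enter.

\subsection{The verification algorithm}\label{se:algorithm}

Let $\I_0$ be a pair with $n$ vectors and $m$ functionals. After dualizing we may assume
$n\le m$. We may also assume $n\ge1$, since a pair without vectors is complete if and only
if it is balanced. Put
\[
\begin{gathered}
 N=m+n,\qquad \lambda=\lceil\log N\rceil,\qquad s=3\lambda,\\
 L=100\lambda^3+20\lceil n^{1/3}\rceil\lambda^2,\qquad \delta=\frac1{8L}.
\end{gathered}
\]
These parameters remain fixed during the computation. For them, the stopping rule
reads as follows.

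\begin{lemma}\label{le:parameters}
Let $\I$ be a reduced pair with at most $n$ vectors and at most $m$ functionals.
Suppose that $\I$ has an $s$-spread list of $L$ distinct settled vectors and an $s$-spread list of
$L$ distinct settled functionals, each of the former incident with each of the latter. Then
$\I$ is complete.
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{le:stop} applies with $K=L$ and $r=6\lambda$. We have $K\le m$ and
$r\le L\le n$, so $\ln(Kr+1)\le\ln N^2\le2\lambda$. Since $L\ge100\lambda^3$ and
$L^3\ge8000\,n\lambda^6$, inequality \eqref{eq:stop} gives
\[
 L\ \le\ 42\lambda^3+\frac{3888\,n\lambda^6}{L^2}\ \le\ 0.42\,L+0.486\,L,
\]
a contradiction.
\end{proof}

If $\I_0$ is not balanced, the algorithm answers ``incomplete''. Otherwise it explores a
binary tree, whose paths from the root to the leaves we call \emph{runs}. A run maintains a reduced pair
$\I$, initially the reduction of $\I_0$, and a set of \emph{marked} elements, initially
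empty. It proceeds in \emph{steps}. A step is performed at an unmarked element $x$ of $\I$
and has two possible outcomes, which give the two children in the tree.

\medskip\noindent
\emph{Descend:} If $\I_x$ is not balanced, the run \emph{rejects} and ends. Otherwise
$\I$ is replaced by the reduction of $\I_x$. The surviving elements keep their marks.

\smallskip\noindent
\emph{Mark:} The element $x$ is marked, and $\I$ is unchanged.

\medskip
In both cases $x$ is no longer an unmarked element of $\I$. So a run has at most $N$ steps.

The steps are organized in \emph{stages}. A stage starts with a set $X$ of
unmarked elements of one kind, with positive integer weights on all elements of the other
kind, and with an empty list. Let $W$ denote the total weight of the weighted
elements which are currently present. As long as the list has fewer than $L$ members and
some element of $X$ is present and unmarked, the following is repeated.
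\begin{enumerate}
\item Let $x$ be the first such element in the input order. Call it \emph{heavy} if the set
$\off(x)$ in the current pair has weight at least $\delta W$, and \emph{light} otherwise.
\item Perform a step at $x$.
\item If $x$ is light and has been marked, append it to the list and double the weights
of the elements of $\off(x)$.
\end{enumerate}
We call a step \emph{exceptional} if it descends at a heavy element or marks a light one.

\begin{lemma}\label{le:stage}
Suppose that a stage starts with total weight $W_0\le N^2$. Then $W\le2W_0$
throughout the stage, the list is always $s$-spread, and at most $20L\lambda$ steps of the
stage are exceptional.
\end{lemma}

\begin{proof}
The total weight increases only when a light element is marked. This happens at most $L$
times, each time with a factor of at most $1+\delta$, and $(1+\delta)^L<2$. Hence
$W\le2W_0\le2N^2\le2^s$. A present element which is not incident with $t$ members of the list has
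weight at least $2^t$, so $t\le s$.

A descent at a heavy element $x$ deletes $\off(x)$ and so multiplies $W$ by at most
$1-\delta$. Just before any step we have $W\ge1$, because $\off(x)\neq\emptyset$ for every
element $x$ of a reduced pair. If there are $h\ge1$ descents at heavy elements, it follows that
$1\le2^s(1-\delta)^{h-1}$, whence $h\le1+8Ls\ln2\le18L\lambda$. Adding the at most $L$
marked light elements completes the proof.
\end{proof}

A run is a sequence of \emph{phases}. Each phase consists of three parts.
\begin{enumerate}
\item[(i)] Let $U$ be the number of unmarked functionals of $\I$. If $U=0$, the run ends.
\item[(ii)] Perform a stage in which $X$ is the set of unmarked vectors. Unmarked
functionals get weight $N$, and marked functionals get weight $1$. If the final list has
fewer than $L$ members, the run ends. Otherwise denote the list by $v_1,\dots,v_L$.
\item[(iii)] Perform a stage in which $X$ is the set of unmarked functionals incident with all of
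$v_1,\dots,v_L$. Every vector gets weight $1$. If the final list has $L$
members, the run ends. Otherwise the next phase begins.
\end{enumerate}
The algorithm answers ``incomplete'' if some run rejects, and ``complete'' otherwise.

\begin{lemma}\label{le:correct}
The answer of the algorithm is correct.
\end{lemma}

\begin{proof}
If $\I_0$ is complete, then all pairs which occur are complete and hence balanced. So no
run rejects.

Let $\I_0$ be incomplete and balanced. Consider the run which, at every step, marks $x$ if
$x$ is settled in the current pair and descends otherwise. Along this run the current pair is
always incomplete. By Lemma~\ref{le:settled}(a), all its marked elements are settled. We show
that the run cannot end by one of the rules in (i)--(iii), so that it must reject.

If it ended in (i), all functionals would be marked. If it ended by the rule in (ii), all vectors would
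be marked. Both cases contradict Lemma~\ref{le:settled}(c).

Suppose that it ends by the rule in (iii), with the list $a_1,\dots,a_L$. We claim that the members of both
lists of this phase are still present. A minor at a vector deletes no vector, and a minor at a functional
deletes no functional. The minors in (iii) delete no $v_i$, by the choice of $X$. Finally,
the reductions delete no marked element, by Lemma~\ref{le:settled}(a) and (b). This proves the
claim. Both stages start with total weight at most $N^2$, so both lists are $s$-spread by
Lemma~\ref{le:stage}, and this property survives the deletion of other elements.
Since $a_k(v_i)=0$ for all $k$ and $i$, Lemma~\ref{le:parameters} shows that the current pair
is complete. This is again a contradiction.
\end{proof}

\begin{lemma}\label{le:runs}
The number of runs is $2^{O(n^{1/3}\log^5N)}$.
\end{lemma}

\begin{proof}
Consider a phase of an arbitrary run which starts with $U\ge1$ unmarked functionals and during
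which the run does not end. The stage in (ii) starts with total weight at most
$NU+m\le2NU$, so its total weight never exceeds $4NU$. When $v_i$ was appended to the list,
it was light. At that moment $\off(v_i)$ therefore contained fewer than $4\delta U$ unmarked
functionals, as each of them had weight at least $N$.

The stage in (iii) exhausts its set
$X$. Hence every functional which is present and unmarked after the phase belonged to
one of these $L$ sets $\off(v_i)$. So fewer than $4\delta LU=U/2$ unmarked functionals are left.

It follows that at most $\lambda$ phases get beyond (i). By Lemma~\ref{le:stage}, a run has at most
$40L\lambda^2$ exceptional steps. At each step exactly one of the two outcomes is
exceptional, and the element $x$ is determined by the earlier outcomes. A run is thus
determined by the positions of its exceptional steps, and the number of runs is at most
\[
 (N+1)^{40L\lambda^2}=2^{O(L\lambda^3)}.
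\]
For $n\ge\lambda^3$ we have $L=O(n^{1/3}\lambda^2)$, and the assertion follows. For
$n<\lambda^3$ we have $n<L$. Then no run gets past its first stage, which has at most $n$
steps, and there are at most $2^n\le2^{\lambda^3}$ runs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:verification}]
By Section~\ref{se:model}, a step takes polynomial time. The tree has depth at most $N$,
so a depth-first search needs polynomial space. Lemmas~\ref{le:correct} and~\ref{le:runs}
now prove the statement on pairs.

For \textsc{Polytope Verification}, first check that all points satisfy $Bx\le c$. If they do,
form the pair on $\R\times\R^d$ with the vectors $(1,p_i)$ and with the $m+1$ functionals given by
$x_0\ge0$ and $cx_0-Bx\ge0$. If this pair is complete, then intersecting its cones with $\{x_0=1\}$ shows that the answer
is \textsc{Yes}. Conversely, if the answer is \textsc{Yes}, then the polyhedron is nonempty and
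bounded. So $Bx\le0$ forces $x=0$, and the pair is complete.
\end{proof}

\subsection{Enumeration and slack matrices}

We pass from decision to search by the usual self-reduction.

\begin{lemma}\label{le:search}
Let $\I$ be an incomplete pair with $m$ functionals whose cone $P$ is pointed. An extreme ray
of $P$ which is not contained in $Q$ can be found with $m$ completeness tests, on pairs which have no
more vectors and no more functionals than $\I$.
\end{lemma}

\begin{proof}
Go through the functionals once, and pass to the minor at a functional whenever this
minor is incomplete. The larger cone of the final pair is a face $F$ of $P$ with
$F\not\subseteq Q$. Every $a\in A$ either vanishes on $F$ or satisfies
$F\cap\ker a\subseteq Q$. Let $u\notin Q$ span an extreme ray of $F$. Then every $a\in A$
which vanishes at $u$ vanishes on $F$. So $F$ is the ray spanned by $u$, and it can be computed
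by linear algebra.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:enumeration}]
For \textsc{Vertex Enumeration}, homogenize the inequalities and the known vertices as in the
proof of Theorem~\ref{th:verification}. We may assume that the polytope is nonempty. Then $P$ is
pointed, and its extreme rays correspond to the vertices. Theorem~\ref{th:verification} and
Lemma~\ref{le:search} either produce a new vertex or show that none is left. Repeating this gives the bound
on the total time, because all vertices have polynomial encoding length and factors polynomial
in $n$ are absorbed by \eqref{eq:time}.

For \textsc{Facet Enumeration}, restrict to the affine hull of the points and move their
barycenter to the origin. The facets then correspond to the vertices of the polar polytope, which is given by $m$ inequalities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:slack}]
We use two characterizations by Gouveia et al.\ \cite[Section~2]{ggk}. A nonnegative matrix $M$ is a slack matrix of a
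polyhedral cone if and only if the cone generated by its rows equals the nonnegative part
of its row space. It is a slack matrix of a polytope of positive dimension if and only if, in addition,
its rank is at least two and its column space contains the all-ones vector.

The first
condition says that the rows of $M$ and the $m$ coordinate functionals form a complete
pair on the row space. It is decided by Theorem~\ref{th:verification}. The other
conditions are checked by Gaussian elimination.
\end{proof}

\section{Related aspects on unbounded polyhedra}

Khachiyan, Boros, Borys, Elbassioni and Gurvich proved that it is $\NP$-complete to decide
whether an unbounded polyhedron has a vertex outside a given list \cite{kbbeg}. In their
problem the extreme directions are not listed, and there can be exponentially many of
them. Theorem~\ref{th:verification} and Lemma~\ref{le:search} apply to every pointed cone. So they
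enumerate the vertices and the extreme directions of a pointed polyhedron in
time \eqref{eq:time}, provided that $n$ counts both. They give no such bound in terms of the number of
vertices alone.

Regular subdivisions illustrate the difference. Let $m$ points
$\alpha\in\Q^d$ with a full-dimensional convex hull be lifted to rational heights $c_\alpha$, where $d\ge1$.
The facets of the polyhedron $\conv\{(\alpha,c_\alpha)\}+\R_{\ge0}\,e_{d+1}$ are of two kinds.
The lower facets correspond to the maximal cells of the subdivision and, for integral
$\alpha$, to the vertices of the tropical hypersurface of
$\min_\alpha(c_\alpha+\langle\alpha,x\rangle)$; see \cite[Section~3.1]{ms}. The vertical facets
correspond to the facets of $\conv\{\alpha\}$. Applying our enumeration to the dual of the homogenization of
this polyhedron, we obtain all maximal cells in time \eqref{eq:time}, where $n$ is the number of facets of
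both kinds. No genericity of the heights is required.

\end{document}
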